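\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb R}

\begin{document}

\title{Finite time blow-up for the forced Boussinesq system with vertical viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the two-dimensional Boussinesq system with vertical viscosity and no heat diffusion can form a singularity in finite time, from smooth data and under a smooth compactly supported body force. A combination of the vorticity and the temperature reduces the coupling to a heat operator on each vertical line, and we use this operator to drive a cascade of echoes.
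\end{abstract}

\maketitle

\section{Introduction}

A long-standing question on buoyancy-driven flows in the plane is how much dissipation, and in which directions, keeps the solutions smooth. The standard setting for it is the anisotropic Boussinesq system
\begin{align}
\label{equ} &\partial_t u+(u\cdot\nabla)u+\nabla P=\nu_h\partial_x^2u+\nu_v\partial_z^2u+\theta e_2+f,\\
\label{eqtheta} &\partial_t\theta+u\cdot\nabla\theta=\kappa_h\partial_x^2\theta+\kappa_v\partial_z^2\theta,\\
\label{eqdiv} &\nabla\cdot u=0.
\end{align}
Here $(x,z)\in\R^2$ and $e_2$ is the vertical unit vector. The unknowns are the velocity $u=(u_1,u_2)$, the temperature $\theta$ and the pressure $P$, and $f$ is a given force. The four coefficients are nonnegative. We write $\omega=\partial_xu_2-\partial_zu_1$ for the vorticity. Let us go through what is known, case by case; the regularity results are stated for $f=0$.

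With full viscosity, smooth solutions are global by the theorems of Chae \cite{Chae} and of Hou and Li \cite{HL}. The same holds with full diffusion \cite{Chae}. Danchin and Paicu \cite{DP} proved that one horizontal term is enough: either $\nu_h>0$ or $\kappa_h>0$ gives global well-posedness.

Vertical dissipation is less effective, because the vorticity is forced by the horizontal derivative $\partial_x\theta$. When both $\nu_v$ and $\kappa_v$ are positive, global regularity was obtained by Cao and Wu \cite{CW}, and Li and Titi \cite{LT} lowered the regularity required of the data. Other distributions of the viscosity are studied in \cite{ACSWXY}. For fractional dissipation we refer to \cite{HKR} and to the recent papers \cite{SWXY}, \cite{LWXY}.

With no dissipation at all, singularities occur. Chen and Hou \cite{CH} proved this for smooth data in the presence of a boundary. Without boundary, C\'ordoba, La\'in-Sanclemente and Mart\'inez-Zoroa \cite{CLM} obtained blow-up with forces of class $C^{1,\alpha}$, and Alp\"oge and Buckmaster \cite{AB} with smooth forces. These two works superpose oscillating layers, each of which amplifies the next one. This strategy is due to C\'ordoba and Mart\'inez-Zoroa; see \cite{CM} and also \cite{ABC}.

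Two cases are left, namely $\nu_v>0$ alone and $\kappa_v>0$ alone. As far as we know, neither global regularity nor blow-up has been proved in either of them, with or without a smooth force. This paper deals with the first one. We show that vertical viscosity, unlike horizontal viscosity, does not prevent singularities in the smoothly forced problem.

Our reduction of the coupling resembles the idea that Elgindi and Rousset \cite{ER} applied to Oldroyd models, after Hmidi, Keraani and Rousset \cite{HKR}. One subtracts from the vorticity an operator applied to the second unknown, so that forcing and dissipation cancel. One then observes that this operator simplifies when it is composed with the Biot--Savart law. In \cite{ER} the simplified coupling is a damping. Here it can be turned into an amplifier.

\subsection{Main Results}

\begin{thm}\label{th1}
Let $\nu>0$ and $T>0$. There exist $\theta_0\in C_c^\infty(\R^2)$ and $f\in C_c^\infty([0,T]\times\R^2)$ such that the system
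\begin{align}
\label{v1} &\partial_t u+(u\cdot\nabla)u+\nabla P=\nu\partial_z^2u+\theta e_2+f,\\
\label{v2} &\partial_t\theta+u\cdot\nabla\theta=0,\\
\label{v3} &\nabla\cdot u=0,
\end{align}
with initial data $(0,\theta_0)$, has a solution $(u,\theta)\in C^\infty([0,T)\times\R^2)$ which is supported in a fixed compact set, is bounded in $C^{1/2}(\R^2)$, and satisfies
\begin{equation}\label{blow}
\lim_{t\to T}\|\partial_x\theta(t)\|_{L^1}=\infty,\qquad \int_0^T\|\omega(t)\|_{L^1}\,dt=\infty .
\end{equation}
\end{thm}

The force is smooth in space and time up to and including $t=T$, and there is no heat source. Solutions in $H^s$, $s>2$, are unique by the usual $L^2$ estimate, so no such solution exists on $[0,T]$ for these data.

The full Laplacian of $u$ consists of four terms. The proof still works when three of them are present.

\begin{thm}\label{th2}
Let $\nu_1,\nu_2,\nu_3\geq0$ with $\nu_1+\nu_3>0$. Theorem \ref{th1} remains true if $\nu\partial_z^2u$ is replaced in \eqref{v1} by
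$$\big(\nu_1\partial_x^2u_1+\nu_2\partial_z^2u_1,\ \nu_3\partial_z^2u_2\big).$$
\end{thm}

\subsection*{Remark 1.}
In the inviscid constructions, each new layer is placed where the gradient of the previous one is almost constant. Vertical viscosity works against this. A layer of amplitude $a\le1$ and vertical frequency $m$ has vertical gradient $am$. A wave confined to one of its strata feels a friction $m^2$, so its expected growth rate is only $a/m$. Our waves extend instead across many strata, and they grow through a sequence of echoes. Echo chains are a known source of long-time growth in kinetic theory and near the Couette flow; see Bedrossian \cite{Bed}, Deng and Masmoudi \cite{DM} and, for the linearized viscous Boussinesq system, Zillinger \cite{Zil}. To obtain growth in a short time, we stop the shear at each resonance.

\subsection*{Remark 2.}
The force is used in an essential way, since it produces this shear. We do not prove blow-up for $f=0$. Our theorems do imply that a proof of global regularity for $f=0$, if there is one, must fail in the presence of a smooth force. By the parabolic scaling, the support of our solution can be made as small as we like. Both theorems therefore also hold on the torus and in any domain, with no-slip or slip boundary conditions.

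\bigskip

Section \ref{secideas} describes the mechanism informally. Section \ref{secprelim} introduces the scales, the background flow and the basic estimates. One generation of the cascade is built in Section \ref{secgen}, and the generations are put together in Section \ref{secproof}.

\section{Main Ideas}\label{secideas}

This section is only a guide to the proof. Take $\nu=1$. The linear part of the vorticity equation is $(\partial_t-\partial_z^2)\omega=\partial_x\theta$. Following \cite{HKR} (compare \cite{ER}), set
$$\Gamma=\omega-R\theta,\qquad R=(\partial_t-\partial_z^2)^{-1}\partial_x .$$
The buoyancy term disappears from the equation for $\Gamma$, and $\Gamma$ will be a small error for all our waves. These waves have a horizontal frequency much larger than their vertical frequency, so that $u_2=\partial_x\Delta^{-1}\omega\approx\partial_x^{-1}\omega$. The two horizontal derivatives cancel, and we are left with
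\begin{equation}\label{law}
u_2\approx(\partial_t-\partial_z^2)^{-1}\theta .
\end{equation}
A wave $b\,e^{i(\xi x+\mu z)}$ thus induces a vertical velocity of size $b/(1+\mu^2)$, \emph{however large $\xi$ is}. With horizontal viscosity it would be at most $b/\xi^2$. We call the wave active if $\mu$ is close to $0$, and dormant if $\mu$ is large. A horizontal shear of size $m/\xi$ changes $\mu$ by $m$. If $\xi\gg m$, a very small smooth flow can therefore switch a wave on or off.

Consider a dormant wave of amplitude $a$ and vertical frequency $m$, with $am\gg1$. We call it the pump. Add an active wave of amplitude $b$ and of much higher horizontal frequency. Through the term $u_2\partial_z\theta$, the two waves produce a dormant wave of amplitude about $am\,b$. We make this third wave active, wait, and repeat. After $N$ such echoes the amplitude is about $(am)^Nb$. The initial seed $b$ can thus be small enough to be created by a smooth force.

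The law \eqref{law} is nonlocal in $z$. During the last echo, the amplified wave therefore also displaces a small smooth patch of temperature lying below the pump. The oscillation printed on this patch is the next pump. We carry it aside, tilt it, and start again. The old pump stays behind, dormant, and does not interact with later generations.

The main technical point is to solve the nonlinear equations to arbitrarily high order although $am$ is large. We do this with time-dependent weights on the Fourier modes, which make the echo interaction perturbative.

\section{Preliminary Tools and Estimates}\label{secprelim}

Theorem \ref{th1} is a special case of Theorem \ref{th2}. After rescaling time, we assume $\nu_1+\nu_3=1$ and set $\nu'=\nu_2-1$. Write $u=(-\partial_z\psi,\partial_x\psi)$, $\omega=\Delta\psi$ and $\{\psi,F\}=\partial_x\psi\,\partial_zF-\partial_z\psi\,\partial_xF$. The system becomes
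\begin{equation}\label{vort}
\partial_t\theta+\{\psi,\theta\}=0,\qquad
\partial_t\omega+\{\psi,\omega\}-\partial_z^2\omega-\nu'\partial_z^4\psi-\partial_x\theta=\operatorname{curl}f .
\end{equation}
We place the singular time at $t=0$.

\subsection{Scales and notation}
Fix an even function $\chi:\R\to[0,1]$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$, with $|\chi^{(j)}|\le C^j(j!)^2$. Let $c_0=1/(4\|\chi'\|_{L^\infty})\le1$. The parameters of generation $n$ are
\begin{gather*}
\eps=2^{-n},\qquad h=\eps^4,\qquad \tau=\eps^6,\qquad \ell=2^{-n^3},\qquad L=2^{(n+1)^3},\\
\lambda=2^{2^n},\qquad k=\lambda^{60},\qquad m=\lambda^{41},\qquad a=\lambda^{-40}.
\end{gather*}
We write the index $n$ only when needed, and a subscript $\pm$ refers to generation $n\pm1$. Thus $am=\lambda$, $\lambda_+=\lambda^2$, $k_+=k^2$ and $\ell_+=1/L$. We also set
$$t_n=-\eps_n^5,\qquad x_n=-20\sum_{j\ge n-1}\ell_j,\qquad \Sigma=[-\ell,\ell]\times[9h,11h].$$

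In Sections \ref{secprelim} and \ref{secgen} we fix an even integer $N\ge100$. The constants $C$, and those implicit in $\lesssim$ and $O(\cdot)$, may depend on $N$ and $\nu'$. They never depend on $n$ or on the pump defined below. We always assume that $n$ is large in terms of $N$. In particular $L^C$ is smaller than any fixed positive power of $\lambda$.

Let $\jb\mu=(1+\mu^2)^{1/2}$. For a function $F(t,y,z)$, we denote by $|\nabla^jF|$ the largest directional derivative of order $j$ in $(y,z)$; this is the norm of the $j$-th differential. Given $\rho(t)\ge0$, we write $F=\cO(\rho)$ if for every $l\geq 0$ there is $C=C(N,l)$ such that
$$|\partial_t^l\nabla^jF(t,y,z)|\le L^C(CL)^j(j!)^2\rho(t)\qquad\text{for all }j\ge0 .$$
These bounds can be added and multiplied. They are stable under differentiation. If $\rho$ is nondecreasing, they are also stable under integration forward in time. Note that $1/\eps$, $1/\ell$ and $\log\lambda$ are $\cO(1)$. The plain symbol $O(\cdot)$ keeps its usual pointwise meaning.

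\begin{defi}\label{defpump}
A \emph{pump} of generation $n$ consists of a number $m^0\in[\lambda^{20},\lambda^{41}]$ and of functions $\Theta^0_q(y,z)$, $|q|\le N$, supported in $\Sigma$, such that $\Theta^0_{-q}=\overline{\Theta^0_q}$ and
$$|\nabla^j\Theta_q^0|\le2a(\eps L)^j(j!)^2\quad(j\ge0),\qquad \Big|\int\Theta^0_1(0,z)\,dz\Big|\ge c_0ah .$$
It represents the temperature $\sum_q\Theta_q^0(y,z)e^{iq(ky+m^0z)}$, where $y=x-x_n$.
\end{defi}

For instance, $m^0=\lambda^{20}$ and $\Theta^0_{\pm1}=a\chi(y/\ell)\chi(z/h-10)$, with no other modes, define a pump. From now on a pump of generation $n$ is given, and $t\in[t_n,0]$.

\subsection{The background flow}
Let $\vartheta(r)=e^{-1/r}/(e^{-1/r}+e^{-1/(1-r)})$ on $(0,1)$, extended by $0$ on the left and by $1$ on the right. We say that a quantity \emph{moves} between two values during a time interval if it is an affine function of $\vartheta(r)$, where $r\in[0,1]$ is the rescaled time.

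We define a position $c(t)$, a frequency $m_1(t)$ and a counter $\sigma(t)$, and we put
$$s=\operatorname{dist}(\sigma,2\mathbb Z),\qquad m_2=s\,m_1,\qquad S=(m^0-m_1)/k,\qquad Q=N!\,.$$
At time $t_n$ we have $(c,m_1,\sigma)=(x_n,m^0,0)$. The following phases then take place in order.
\begin{enumerate}
\item[(a)] Nothing changes for a time $\tau$.
\item[(b)] First $c$ moves to $x_n+10\ell_-$, and then $\log m_1$ moves to $\log m$, each in time $\tau$. This phase ends at a time $t^\flat$.
\item[(c)] From now on $m_1=m/(1-s/k)$. The counter goes from $0$ to $N+1/Q$ by moves of size $1/Q$, each of duration $\eps\tau$. At each of the values $0,1,\dots,N$ it \emph{pauses} for a time $\tau$. At the value $N-1/Q$ it \emph{stops} for a time $\eps\tau$, during which $c$ moves to $x_{n+1}$. This stop ends at a time $t^\sharp$.
\item[(d)] After the last move, $c$, $m_1$ and $\sigma$ are constant.
\end{enumerate}
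The first three phases last at most $C\tau$, so they end before $t_{n+1}$. The times in (a), (b), (d) and in the stop are called \emph{quiet}. We have $S=\cO(\lambda^{-19})$ and
\begin{equation}\label{eik}
\dot m_1=-k\dot S\quad\text{for all }t,\qquad \dot m_2=-k^2\dot S\quad\text{for }t\ge t^\flat,
\end{equation}
because $m_2=k(m_1-m)$ for $t\geq t^\flat$. The background stream function is
\begin{equation}\label{back}
\bar\psi_n=-\dot c\,\chi(x)(z-10h)\chi\Big(\frac{z-10h}{4h}\Big)-\frac{\dot S}2z^2\chi(z)\chi\Big(\frac{x-c}{4\ell}\Big).
\end{equation}
Its two terms are never present at the same time. Put $y=x-c(t)$. The velocity of \eqref{back} equals $(\dot c+\dot Sz,0)$ on $\{|y|\le2\ell,\ 8h\le z\le12h\}$. When $\dot c=0$, this is true on all of $\{|y|\le2\ell,\ |z|\le\frac12\}$.

The patches on which the pumps will be printed are
$$B_n(x,z)=\lambda_n^{-5}h_n\,\chi\big(2(x-x_n)/\ell_n\big)\chi(z/h_n-10).$$
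Let $\bar B$ be the result of transporting $B_n+B_{n+1}$ by the flow \eqref{back}. Explicitly,
\begin{equation}\label{barB}
\bar B=B_n(x_n+y-Sz,z)+B_{n+1}(x-\tilde Sz,z),\qquad \tilde S=\big(S(t)-S(t^\sharp)\big)\mathbf 1_{t\ge t^\sharp}.
\end{equation}
Hence $\bar B=\cO(\lambda^{-5})$. In the variables $(y,z)$, the first term is supported in $\Sigma$, and for $t\ge t^\sharp$ the second one is supported in $\Sigma_+$. In phase (d) we have $\tilde S=0$ again.

\subsection{Profiles}
As in nonlinear geometric optics (see for instance \cite{JMR}), we treat the phases as independent variables. A \emph{profile} is a real trigonometric polynomial
$$F=\sum_{|p|,|q|\le C}F_{pq}(t,y,z)\,e^{i(p\beta+q\alpha)} .$$
Its \emph{realization} is the function of $(t,x,z)$ obtained by setting $y=x-c(t)$, $\alpha=ky+m_1z$ and $\beta=k^2y+m_2z$. On the mode $(p,q)$, the derivatives $\partial_x$ and $\partial_z$ become
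$$D_x=\partial_y+i\xi,\qquad D_z=\partial_z+i\mu,\qquad\text{where}\quad \xi=pk^2+qk,\quad\mu=m_1(ps+q).$$
Brackets of profiles are formed with $D_x$ and $D_z$. We always have $|\mu|\lesssim m$. Moreover $|\xi|$ is comparable to $k^2$ if $p\ne0$, and to $k$ if $p=0\ne q$.

A pair of profiles $X=(\Theta,\Psi)$ is \emph{admissible} if $\Psi_{00}=0$, if only modes with $|p|\le N$ occur, and if the following conditions hold.
\begin{enumerate}
\item[(A1)] $X$ is supported in $|y|\le\ell$, $|z|\le\frac12$. Its modes with $p\ne0$ vanish for $t\le t^\flat$.
\item[(A2)] The first component is supported in $\Sigma$ for $t\le t^\sharp$, and in $\Sigma\cup\Sigma_+$ afterwards. At quiet times the same holds for the second component.
\item[(A3)] For $t\ge t^\sharp$, the modes with $q\ne0$ are supported in $\Sigma$.
\end{enumerate}
On the support of such a pair, the background velocity is $(\dot c+\dot Sz,0)$ and the background vorticity is constant in space. Add the realization of $X$ to $(\bar B,\bar\psi_n)$. By \eqref{eik}, the left-hand sides in \eqref{vort} change by the realizations of
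\begin{align*}
E^1(X)&=\partial_t\Theta+\dot Sz\partial_y\Theta+\{\Psi,\Theta+\bar B\},\\
E^2(X)&=(\partial_t+\dot Sz\partial_y-D_z^2)\Omega+\{\Psi,\Omega\}-\nu'D_z^4\Psi-D_x\Theta,\qquad\Omega=(D_x^2+D_z^2)\Psi .
\end{align*}
We denote by $E(X)$ the pair $(E^1,E^2-E^2_{00})$. The mode $E^2_{00}$ does not oscillate and will be left to the force.

The pair $E(X)$ satisfies (A1)--(A3) as well. Indeed, all the operations involved are local, and $\Psi$ does not meet the second term of \eqref{barB} before $t^\sharp$. The latter fact follows from (A2) at quiet times and from (A1) at the other times.

\begin{lemm}\label{lemmu}
Let $(p,q)\neq(0,0)$ and $|p|\le N$, and assume $t>t^\flat$ if $p\neq0$. Then $\mu=\cO(\jb\mu)$. Moreover $|\mu|\ge\lambda^{20}$ in each of the following cases: $p=0$; $t$ is quiet; $q\ne0$ and $t\ge t^\sharp$.
\end{lemm}

\begin{proof}
We have $m_1=\cO(m_1)$ and $m_1\geq\lambda^{20}$, which settles the case $p=0$. Let $p\neq0$. For $l\geq1$ and $r\le\frac12$ we have $|\vartheta^{(l)}(r)|\le C_lr^{-2l}e^{-1/r}$. Treating separately the cases $r\ge1/(2\log m)$ and $r<1/(2\log m)$, we bound this by $C_l((\log m)^{2l}\vartheta(r)+1/m)$. Since $\vartheta(1-r)=1-\vartheta(r)$, it follows that
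$$|\partial_t^ls|\le L^C\big(\operatorname{dist}(s,Q^{-1}\mathbb Z)+1/m\big).$$
Now $q/p\in Q^{-1}\mathbb Z$, so this distance is at most $|s+q/p|\le|\mu|/m$. This gives $\mu=\cO(\jb\mu)$.

At quiet times after $t^\flat$ we have $s=1/Q$, hence $|ps+q|\ge1/Q$. For $t\ge t^\sharp$ we have $s\le1/Q$, hence $|ps+q|\ge\frac12$ if $q\ne0$.
\end{proof}

\subsection{The vertical heat operator}
Let $G_t(z)=(4\pi t)^{-1/2}e^{-z^2/4t}$. The propagator $\mathcal U(t,t')$ of $\partial_t-D_z^2$ is the convolution in $z$ with
\begin{equation}\label{kernel}
\exp\Big(-\int_{t'}^t(\mu-\bar\mu)^2\Big)e^{-i\bar\mu z}G_{t-t'}(z),
\end{equation}
where $\bar\mu$ is the mean of $\mu$ on $[t',t]$. The modulus of this kernel is at most $G_{t-t'}$. We set $\mathcal HF(t)=\int_{t_n}^t\mathcal U(t,t')F(t')\,dt'$. We shall need a version of $\mathcal H$ which preserves compact supports and is local on dormant modes.

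\begin{lemm}\label{lemH}
Fix a mode $(p,q)\ne(0,0)$ with $|p|\le N$. Let $F=\cO(\rho)$, with $\rho$ nondecreasing, be supported in $|z|\le r$, where $\eps\le r\le1$. If $p\neq0$, assume that $F=0$ for $t\le t^\flat$. Put $\chi_\mu=\chi(\mu/\lambda^{10})$ and
$$\mathcal PF=\chi_\mu\,\chi\Big(\frac z{4r}\Big)\mathcal HF+(1-\chi_\mu)\mu^{-2}F .$$
Then $\mathcal PF=\cO(\rho\jb\mu^{-2})$ and $(\partial_t-D_z^2)\mathcal PF=F+\cO(\lambda^{-10}\rho)$.
\end{lemm}

\begin{proof}
By Lemma \ref{lemmu}, the second term of $\mathcal PF$ is $\cO(\rho\jb\mu^{-2})$, and its image under $\partial_t-D_z^2$ is $(1-\chi_\mu)F+\cO(\lambda^{-10}\rho)$. If $p=0$, then $\chi_\mu=0$ and we are done. Let $p\ne0$ and $Y=\mathcal HF$. We claim that
\begin{equation}\label{ode}
\int_{t^\flat}^te^{-\int_{t'}^t\mu^2}\jb{\mu(t')}^j\,dt'\le L^C\jb{\mu(t)}^{j-2},\qquad j=0,1 .
\end{equation}
By Lemma \ref{lemmu}, there is $\delta=L^{-C}$ such that $\jb\mu$ varies by at most a factor $2$ on intervals of length $\delta$. The times $t'\ge t-\delta$ thus contribute $O(\jb{\mu(t)}^{j-2})$. The integral with $j=2$ is at most $2$ for every $t$. Hence the earlier times contribute $O(e^{-\delta\jb{\mu(t)}^2/4})=O(\delta^{-1}\jb{\mu(t)}^{-2})$. This proves \eqref{ode}.

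Consider first spatial derivatives only. By \eqref{kernel}, those of $Y$ obey the bound $\cO(\rho)$. We write
$$\partial_tY+\mu^2Y=F+2i\mu\partial_zY+\partial_z^2Y$$
and use \eqref{ode} twice. This improves the bound to $\rho\jb\mu^{-1}$, and then to $\rho\jb\mu^{-2}$. For time derivatives we argue by induction on $l$. The function $\partial_t^lY$ solves the same equation with zero data. Its source is $\partial_t^lF$ plus terms in which time derivatives of $2i\mu\partial_z-\mu^2$ act on lower order time derivatives of $Y$. The spatial derivatives of this source obey the bound $\cO(\rho)$, so the same argument applies. Thus $Y=\cO(\rho\jb\mu^{-2})$.

It remains to estimate the errors due to the two cutoffs. The term containing $\partial_t\chi_\mu$ is $\cO(\lambda^{-20}\rho)$. The derivatives of $\chi(z/4r)$ are supported in $|z|\ge2r$. There \eqref{kernel} and $t-t'\le\eps^5$ give an additional factor $e^{-\eps^{-3}/4}$, which is at most $C_M\lambda^{-M}$ for every $M$. In that region $\partial_tY=D_z^2Y$, so time derivatives only cost powers of $\lambda$.
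\end{proof}

\subsection{Weights and nonlinear estimates}
Let $\eta=1/(4N)$, $\Lambda=\lambda^{1+\eta}$ and $d_{pq}=\min(1,|ps+q|)$. We set $W_{0q}=a$. For $p\ne0$, we set $W_{pq}=0$ if $t\le t^\flat$, and
$$W_{pq}=\lambda^{-60}\big(\lambda^{-10-N}\Lambda^{\sigma}\big)^{|p|}\Lambda^{d_{pq}}\qquad\text{if }t>t^\flat .$$
These weights are nondecreasing in time, since $|\dot d_{pq}|\le|p|\dot\sigma$. We also have
\begin{equation}\label{Wmax}
\lambda^{-10-N}\Lambda^{N+2/Q}\le\lambda^{-9},\qquad\text{hence}\quad W_{pq}\le\lambda^{-58-9|p|}\le\lambda^{-67}\quad(p\ne0).
\end{equation}
Let $w_{pq}=i\xi\Psi_{pq}$. This is the leading part of the vertical velocity. We say that $X$ \emph{has size} $\delta$ if
$$\Theta_{pq}=\cO(\delta W_{pq}),\qquad w_{pq}=\cO(\delta W_{pq}\jb\mu^{-2}).$$
An error term $(F^1,F^2)$ has size $\delta$ if $F^1_{pq}=\cO(\delta W_{pq})$ and $F^2_{pq}=\cO(\delta|\xi|W_{pq})$. We decompose
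$$E(X)=\mathcal LX+\mathcal M(X,X)+\mathcal AX+\mathcal B(X,X),$$
where
\begin{align*}
(\mathcal LX)_{pq}&=\Big(\partial_t\Theta_{pq},\ i\xi\big[(\partial_t-D_z^2)w_{pq}-\Theta_{pq}\big]\Big),\\
\mathcal M(X,\tilde X)_{pq}&=\Big(\mathbf 1_{p\neq0}\ im_1\sum_{q'}(q-q')\,w_{pq'}\tilde\Theta_{0,q-q'},\ 0\Big),
\end{align*}
and $\mathcal A$, $\mathcal B$ collect the other linear and bilinear terms. For $p\neq0$, the second component of $\mathcal LX$ is $(\partial_t-D_z^2)\Gamma$, where $\Gamma=i\xi(w-\mathcal H\Theta)$ is the combined unknown of Section \ref{secideas}. The term $\mathcal M$ is the echo interaction.

\begin{lemm}\label{lemNL}
Let $X$ and $\tilde X$ be admissible and of size $1$ on some time interval. The following holds on that interval.
\begin{enumerate}
\item The terms $\mathcal AX$, $\mathcal B(X,\tilde X)$ and $\mathcal M(X,\tilde X)$ have sizes $\lambda^{-5}$, $\lambda^{-16}$ and $\lambda^{-\eta}$ respectively.
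\item $E^2_{00}(X)=\cO(\lambda^{-14})$.
\item We have $\dot Sz\partial_y+\{\Psi,\cdot\}=V\cdot\nabla_{y,z,\alpha,\beta}$, where
$$V=\big(\dot Sz-D_z\Psi,\ D_x\Psi,\ m_1D_x\Psi-kD_z\Psi,\ m_2D_x\Psi-k^2D_z\Psi\big)=\cO(\lambda^{-19}).$$
For $t\le t^\flat$, the variable $\beta$ and the last component of $V$ are omitted.
\end{enumerate}
\end{lemm}

\begin{proof}
On each nonzero mode we have $(|\xi|+m^2)/\xi^2\lesssim\lambda^{-38}$. Therefore
\begin{equation}\label{modes}
D_x\Psi=\cO\Big(\frac W{\jb\mu^2}\Big),\qquad D_z\Psi=\cO\Big(\frac W{|\xi|\jb\mu}\Big),\qquad \Omega=i\xi w+\cO\Big(\lambda^{-38}\frac{|\xi|W}{\jb\mu^2}\Big),
\end{equation}
and $D_z^4\Psi$, $\partial_y\Theta$ are $\cO(\lambda^{-38}|\xi|W)$. Since $\dot S=\cO(\lambda^{-19})$ and $\bar B=\cO(\lambda^{-5})$, this gives the bound for $\mathcal A$. It also gives (3): the modes with $p\ne0$ contribute at most $mW\le\lambda^{-26}$ to $V$, and those with $p=0$ at most $ka/m=\lambda^{-21}$.

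Now let a mode $(p_1,q_1)$ of $\Psi$ act on a mode $(p_2,q_2)$ of $\tilde X$. We label the associated quantities by $1$ and $2$. Those of the output mode $(p_1+p_2,q_1+q_2)$ carry no label. By \eqref{modes},
$$\{\Psi_1,\tilde\Theta_2\}=\cO(KW_1W_2),\qquad\{\Psi_1,\tilde\Omega_2\}=\cO\Big(\frac{|\xi_2|}{\jb{\mu_2}^2}KW_1W_2\Big),\qquad K=\frac{\jb{\mu_2}}{\jb{\mu_1}^2}+\frac{\jb{\xi_2}}{|\xi_1|\jb{\mu_1}} .$$

\emph{Case $p_1=p_2=0$.} Here $K\lesssim1$, so $KW_1W_2\lesssim\lambda^{-40}W$. We have $|\xi_2|\lesssim|\xi|$ unless the output is $(0,0)$. In that event the second bracket is $\cO(ka^2)=\cO(\lambda^{-20})$.

\emph{Case $p_1=0\ne p_2$.} Here $t>t^\flat$, $K\lesssim k/m$, $W_2\le\Lambda W$ and $|\xi_2|\lesssim|\xi|$. Both brackets have size $\lambda^{-19}$.

\emph{Case $p_1\ne0\ne p_2$.} Here $K\lesssim\jb{\mu_2}\lesssim m$ and $W_1W_2\le\lambda^{-60}\Lambda^2W$, so $KW_1W_2\lesssim\lambda^{-16}W$. If $p_1+p_2\ne0$, then $|\xi_2|\lesssim|\xi|$. If $p_1+p_2=0$, the second bracket is $\cO(k^2W_1W_2)=\cO(\lambda^{-14})$ by \eqref{Wmax}, and $\lambda^{-14}=\lambda^{-34}ka$. Together with the first case and $\partial_y\Theta_{00}=\cO(a)$, this proves (2).

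\emph{Case $p_1\ne0=p_2$.} Here $W_1\le\Lambda W$. The second bracket is $\cO(kaW_1)$, while $|\xi|\gtrsim k^2$. The first one is $iq_2m_1w_1\tilde\Theta_2+\cO(aW_1)$. So only the contribution to $\mathcal M$ is left. It vanishes if $q_2=0$, and it is $\cO(\lambda\jb{\mu_1}^{-2}W_1)$ otherwise. If $q_2\ne0$, then $d_1+d\ge1$, hence
$$W_1=\Lambda^{d_1-d}W\le\Lambda^{2d_1-1}W .$$
By convexity, $\Lambda^{d_1}\le1+\Lambda d_1\le1+|\mu_1|$. Thus $\lambda\jb{\mu_1}^{-2}W_1\le2\lambda\Lambda^{-1}W=2\lambda^{-\eta}W$.
\end{proof}

\section{Construction of One Generation}\label{secgen}

Let $A=\Theta_1^0/a$ and $A_*=\int A(0,z)\,dz$, so that $c_0h\le|A_*|\le4h$. Set
$$\gamma=\int_0^\tau\!\!\int_0^tG_{t-t'}(0)\,dt'dt=\frac{2\tau^{3/2}}{3\sqrt\pi},\qquad b_j=\lambda^{j-N-70}.$$
The seed is the profile
$$\Theta^{\rm s}=2\vartheta\Big(\frac{t-t^\flat}{\eps\tau}\Big)\phi_0\cos\beta,\qquad\phi_0=b\,\chi(y/\ell)\chi(z/h-10),$$
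where $b>0$ is defined by
\begin{equation}\label{seed}
\gamma\,(\lambda\gamma|A_*|)^N\,b\,h\int\chi=2c_0\lambda^{-70}.
\end{equation}
Then $L^{-C}b_0\le b\le L^Cb_0$. We write $\Theta^0=\sum_q\Theta_q^0e^{iq\alpha}$, and we denote by $\Pi$ the projection on the modes with $|p|\le N$.

\subsection{Step 1: the approximate solution}

\begin{lemm}\label{lem1}
There is an admissible pair $X=X_n$ of size $1$ such that $\Theta(t_n)=\Theta^0$ and such that $\Pi E(X)-(\partial_t\Theta^{\rm s},0)$ has size $\lambda^{-N-60}$. It satisfies
\begin{equation}\label{res}
E(X)=\cO(\lambda^{-N}),\qquad\Theta_{0q}=\Theta_q^0+\cO(\lambda^{-5}a).
\end{equation}
\end{lemm}

\begin{proof}
We start from $X=(\Theta^0+\Theta^{\rm s},0)$. This pair is admissible, has size $1$ and is supported in $|z|\le\eps$. Its error $F=\Pi E(X)-(\partial_t\Theta^{\rm s},0)$ has size $1$.

Suppose that $X$ is admissible, of size $1$ and supported in $|z|\le r$, and that its error has size $\delta\le1$. We define a correction $\tilde X$, with $\tilde\Psi_{00}=0$, by
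$$\tilde\Theta_{pq}=-\int_{t_n}^tF^1_{pq}\,dt',\qquad\tilde w_{pq}=\mathcal P\Big(\tilde\Theta_{pq}-\frac{F^2_{pq}}{i\xi}\Big).$$
The weights are nondecreasing, so Lemma \ref{lemH} applies. It shows that $\tilde X$ has size $\delta$ and that $\mathcal L\tilde X+F$ has size $\lambda^{-10}\delta$.

The correction is real and is supported in $|y|\le\ell$, $|z|\le4r$. In the situations where (A2) and (A3) restrict the support of $\tilde\Psi$, Lemma \ref{lemmu} shows that $\mathcal P$ is the multiplication by $\mu^{-2}$. Since $F$ satisfies (A1)--(A3), the pair $\tilde X$ is admissible as long as $4r\le\frac12$. By Lemma \ref{lemNL}, the error of $X+\tilde X$ has size $\lambda^{-\eta}\delta$.

We repeat this $4N(N+60)$ times. This number depends only on $N$. Hence the constants have the allowed form, and the support stays in $|z|\le C\eps\le\frac12$. This produces $X$.

We have $|\xi|W\lesssim\lambda^{53}$ and $\partial_t\Theta^{\rm s}=\cO(b_0)$. By Lemma \ref{lemNL} and \eqref{Wmax}, the modes of $E(X)$ with $|p|>N$ are $\cO(k^2\lambda^{-58-9N})$. This gives the first bound in \eqref{res}. The second one follows by integrating the first equation in time, since $\mathcal M$ has no mode with $p=0$.
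\end{proof}

\subsection{Step 2: amplification by echoes}
For $0\le j\le N$, let $J_j$ be the set of times in phase (c) at which $|\sigma-j|\le\frac12$. These are consecutive intervals. Each of them consists of a pause and of a set of measure $O(\eps\tau)$.

\begin{lemm}\label{lem2}
For $|y|\le\ell_+$ and $0\le z\le12h$, we have
$$\int_{J_N}w_{10}\,dt=2c_0\lambda^{-70}(1+O(\eps)).$$
\end{lemm}

\begin{proof}
Let $q_j=0$ for even $j$ and $q_j=-1$ for odd $j$. The mode $(1,q_j)$ has $\mu=0$ during the pause at $\sigma=j$. On $J_j$ we have $W_{1q}\le b_0\Lambda^{j+3/2}\le\lambda^2b_j$ for all $q$. If $q\ne q_j$, we also have $|\mu|\ge m/2$ there, hence $w_{1q}=\cO(\lambda^{-80}b_j)$. By Lemmas \ref{lemNL} and \ref{lem1}, the modes with $p=1$ therefore satisfy on $J_j$
\begin{align}
\label{red1}\partial_t\Theta_{1q}&=-im(q-q_j)\Theta^0_{q-q_j}w_{1q_j}+\partial_t\Theta^{\rm s}_{1q}+\cO(\lambda^{-2}b_j),\\
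\label{red2}(\partial_t-D_z^2)w_{1q}&=\Theta_{1q}+\cO(\lambda^{-2}b_j).
\end{align}
For $j\ge1$, let $\phi_j$ be the value of $\Theta_{1q_j}$ at the beginning of $J_j$. All the $\phi_j$ are supported in $\Sigma$, by (A2). For fixed $y$, put $M_j=\int\phi_j\,dz$ and $\|\phi_j\|=\int|\phi_j|\,dz$.

By \eqref{red1}, we have $\Theta_{1q_j}=\phi_j+\cO(\lambda^{-2}b_j)$ on $J_j$. The only exception is the initial time interval of length $\eps\tau$ in $J_0$, where $\phi_0$ carries the factor $\vartheta\in[0,1]$. At the beginning of $J_j$, the function $w_{1q_j}$ vanishes if $j=0$. If $j\geq1$, it is $\cO(\lambda^{-80}b_j)$, because $s=\frac12$ at that time.

We solve \eqref{red2} for $q=q_j$ by Duhamel's formula and integrate over $J_j$. When $t'$ and $t$ both lie in the pause, the kernel of $\mathcal U(t,t')$ is $G_{t-t'}$. By \eqref{kernel}, the remaining pairs $(t',t)$ and the factor $\vartheta$ contribute $O(\eps\tau^{3/2}\|\phi_j\|)$. Finally,
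$$\int_0^\infty|G_t(\zeta)-G_t(0)|\,dt=\frac{|\zeta|}2\lesssim\eps\sqrt\tau\qquad\text{for }|\zeta|\le12h .$$
We conclude that, for $0\le z\le12h$,
\begin{equation}\label{kick}
\int_{J_j}w_{1q_j}\,dt=\gamma\big(M_j+O(\eps\|\phi_j\|)\big)+O(\lambda^{-1}b_j).
\end{equation}

For $j<N$, we now integrate \eqref{red1} over $J_j$ with $q=q_{j+1}$. At the beginning of $J_j$, the weight of this mode is at most $b_0\Lambda^j\le\lambda^{1/4}b_j$. Let $A_j=i\overline A$ for even $j$ and $A_j=-iA$ for odd $j$. We get
\begin{equation}\label{rec}
\phi_{j+1}=\lambda\gamma A_j\big(M_j+O(\eps\|\phi_j\|)\big)+O(\lambda^{1/2}b_j).
\end{equation}

Let $|y|\le\ell_+=1/L$. By Definition \ref{defpump}, $|A|\le2$ and $|A(y,z)-A(0,z)|\le2\eps$. We claim that $\|\phi_j\|\lesssim|M_j|$ and $|M_j|\ge L^{-C}b_j$ for all $j\le N$. This holds for $j=0$, where $M_0=bh\int\chi$. If it holds for $j$, then \eqref{rec} reads
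$$\phi_{j+1}=\lambda\gamma M_j\big(A_j(0,z)+O(\eps)\big),\qquad 9h\le z\le11h.$$
Since $|A_*|\ge c_0h$, the claim follows for $j+1$. Moreover $M_{j+1}/M_j$ equals $i\lambda\gamma\overline{A_*}$ for even $j$ and $-i\lambda\gamma A_*$ for odd $j$, up to a factor $1+O(\eps)$. As $N$ is even,
$$M_N=(\lambda\gamma|A_*|)^NM_0\,(1+O(\eps)).$$
The lemma now follows from \eqref{kick} and \eqref{seed}.
\end{proof}

\subsection{Step 3: the new pump}
For $t\ge t_{n+1}$, by (A2), the pair $X$ splits into a part supported in $\Sigma$ and a part supported in $\Sigma_+$. By (A3), the second part contains only modes $(p,0)$. We set
$$m^0_+=m_2(t_{n+1})+1/h_+,\qquad Y_{0q}=\mathbf 1_{\Sigma_+}X_{q0}\,e^{-iqz/h_+}.$$
In this way the second part is rewritten as a pair $Y$ of profiles in the phase $\alpha_+=k_+y+m_+^0z$, with the same realization.

\begin{lemm}\label{lem3}
The number $m_+^0$ and the temperature modes of $Y(t_{n+1})$ form a pump of generation $n+1$.
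\end{lemm}

\begin{proof}
We have $m/Q\le m_2(t_{n+1})\le2m/Q$, so $m_+^0$ is in the required range.

Consider the region $8h_+\le z\le12h_+$, $t\ge t^\sharp$. There $\sigma+s\le N+2/Q$, so \eqref{Wmax} gives $W_{p0}\le\lambda^{-60-9|p|}$ for $p\neq0$. Also $\bar B=B_{n+1}+\cO(\lambda^{-29})$ by \eqref{barB}. The first equation in \eqref{res} becomes
$$\partial_t\Theta=-V\cdot\nabla\Theta-w\,\partial_zB_{n+1}+\cO(\lambda^{-98}),\qquad\Theta(t^\sharp)=0,$$
where $V=\cO(\lambda^{-19})$ and $w\,\partial_zB_{n+1}=\cO(\lambda^{-79})$. Starting from $\Theta=\cO(\lambda^{-40})$ and using this equation three times, we find $\Theta=\cO(\lambda^{-79})$. Using it once more, we obtain
$$\Theta(t_{n+1})=-\partial_zB_{n+1}\int_{t^\sharp}^{t_{n+1}}w\,dt+\cO(\lambda^{-98}).$$
The modes with $|p|\ne1$ are thus $\cO(\lambda^{-88})$. For $p=1$ we may replace the interval of integration by $J_N$, with an error $\cO(m^{-2}\lambda^{-67})$ in the integral. Indeed $s\ge1/Q$ on the symmetric difference of the two intervals. Let $\zeta=z/h_+-10$, and recall that $a_+=\lambda^{-80}$. Lemma \ref{lem2} gives, on $\Sigma_+$,
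$$\Theta_{10}(t_{n+1})=-a_+\big(2c_0\,\chi(2y/\ell_+)\chi'(\zeta)+O(\eps)\big).$$
By the choice of $c_0$, all the new modes are bounded by $a_+$. Moreover
$$\Big|\int\chi'(\zeta)e^{-i\zeta}d\zeta\Big|=\int\chi(\zeta)\cos\zeta\,d\zeta\ge2\sin\tfrac12>0.9,$$
which yields the lower bound in Definition \ref{defpump}.

It remains to estimate the derivatives. Let $F$ be one of the new modes divided by $a_+$, and let $J=2^{n+1}$, so that $2^J=\lambda^2$. We know that $|F|\le1$ and $F=\cO(\lambda)$. Hence $|\nabla^jF|\le2^J(CL)^j(j!)^2$ for all $j$. For $j\ge J$, this is at most $(2CL)^j(j!)^2$. For $j<J$, we apply on each straight line Kolmogorov's inequality \cite{Kol},
$$\|F^{(j)}\|_{L^\infty(\R)}\le\frac\pi2\|F\|_{L^\infty(\R)}^{1-j/J}\|F^{(J)}\|_{L^\infty(\R)}^{j/J}.$$
It gives $|\nabla^jF|\le2(2CLJ^2)^j$. Since $L_+/L\ge2^{3n^2}$, we have $2CLJ^2\le\eps_+L_+$, and the proof is complete.
\end{proof}

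\subsection{Step 4: matching two generations}
We apply Lemma \ref{lem1} to the new pump, with $N_+\in\{N,N+2\}$, and call the result $X_+$. During phase (a) of generation $n+1$, the pairs $Y$ and $X_+$ are approximate solutions of the same equations. In the next lemma, sizes, operators and the symbol $\cO$ are those of generation $n+1$, while $\lambda$ still means $\lambda_n$.

\begin{lemm}\label{lem4}
On $[t_{n+1},t_{n+1}+\tau_+]$, the difference $Z=Y-X_+$ has size $\lambda^{80-N}$. Consequently the pair
$$X_+^*=X_++\chi\Big(\frac{t-t_{n+1}}{\tau_+}\Big)Z$$
is admissible, has size $1$, equals $Y$ near $t_{n+1}$, and satisfies $E(X_+^*)=\cO(\lambda^{120-N})$.
\end{lemm}

\begin{proof}
By the previous proof, $Y$ has size $\lambda^{11}\le\lambda_+^6$. By \eqref{res}, both $E(Y)$ and $E(X_+)$ have size $\lambda^{80-N}$. Only modes with $p=0$ occur, so $\mathcal M$ vanishes and
$$\mathcal LZ=E(Y)-E(X_+)-\mathcal AZ-\mathcal B(Z,Y)-\mathcal B(X_+,Z).$$
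Assume that $Z$ has size $\delta$. By Lemma \ref{lemNL}, $\mathcal LZ$ has size $\delta'=\lambda^{80-N}+\lambda_+^{-5}\delta$. The temperature of $Z$ vanishes at $t_{n+1}$, so it is $\cO(\delta'a_+)$. For the velocity of $Z$ we write
$$\mu^2w=(\partial_t-D_z^2)w-(\partial_t-2i\mu\partial_z-\partial_z^2)w .$$
The first term on the right is $\cO(\delta'a_+)$ by what precedes. The second one is $\cO(\lambda_+^{-20}\delta a_+)$, because $|\mu|\ge\lambda_+^{20}$. Hence $Z$ has size $\delta'$. We start from $\delta=\lambda_+^6$ and repeat this $N$ times, which proves the first claim.

By Lemma \ref{lemNL} again, $E(X_+^*)-E(X_+)$ has size $\lambda^{80-N}$. Since $k_+a_+=\lambda^{40}$, the last claim follows.
\end{proof}

\section{Proof of Theorems \ref{th1} and \ref{th2}}\label{secproof}

\subsection{Step 1: assembling the generations}
For each $N$, the results of Section \ref{secgen} hold for all large $n$, uniformly with respect to the pump. We can therefore choose $n_0$ with $|t_{n_0}|<T$, and even integers $N_n\to\infty$ with $N_{n_0}=100$ and $N_{n+1}-N_n\in\{0,2\}$, such that these results hold for every $n\ge n_0$. We take $n_0$ so large, and let $N_n$ grow so slowly, that the following also holds. In each of the finitely many bounds $\cO(\rho)$ proved for generation $n$, the derivatives of order at most $N_n$ are bounded by $\lambda_n\rho$. From now on, constants do not depend on $N_n$.

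We start from the example given after Definition \ref{defpump} and put $X^*_{n_0}=X_{n_0}$. Lemmas \ref{lem1}, \ref{lem3} and \ref{lem4} then define $X_n$ and $X_n^*$ for all $n\geq n_0$.

Let $\bar\psi=\sum_{n\geq n_0}\bar\psi_n$, where $\bar\psi_n$ is extended by zero outside $[t_n,t_{n+1}]$. For fixed $j$ and large $n$, formula \eqref{back} gives
$$\|\bar\psi_n\|_{C^j_{t,x,z}}\le C_j\,\ell_{n-1}\eps_n^{-C_j}+C_j\lambda_n^{-18}.$$
This is summable, so $\bar\psi$ is smooth up to $t=0$. The function $\sum_{n\geq n_0}B_n$ is smooth as well. Hence its transport $\bar\theta$ by the flow of $\bar\psi$ is smooth up to $t=0$.

For $t\in[t_n,t_{n+1}]$, we define $(\theta^{\rm app},\psi)$ as the sum of three contributions: the background $(\bar\theta,\bar\psi)$, the realization of $X_n^*$, and, for $n_0\le j<n$, the realization of the part of $X_j$ supported in $\Sigma_j$. By Lemma \ref{lem4}, this pair is smooth on $[t_{n_0},0)\times\R^2$. It is supported in $[-1,1]^2$.

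Let us check that generation $n$ meets neither the old pumps nor the unused patches. These lie in the rectangles
$$\{|x-x_{j+1}|\le2\ell_j\}\times[8h_j,12h_j]\quad(j<n),\qquad\{|x-x_j|\le\ell_j\}\times[9h_j,11h_j]\quad(j\ge n+2).$$
The first term of \eqref{back} is supported at other heights, and so is $X_n^*$ at quiet times. The second term of \eqref{back}, and $X_n^*$ at the remaining times, are supported in
$$x_n+6\ell_{n-1}\le x\le x_{n+1}+4\ell_n .$$
The old rectangles lie in $x\le x_n+2\ell_{n-1}$, and the unused ones in $x\ge x_{n+1}+19\ell_n$. So there are no cross terms, and $\bar\theta$ coincides with $\bar B$ wherever the latter was used.

Call a sequence of functions $F_n$ \emph{negligible} if $\|F_n\|_{C^j_{t,x,z}}=O(\lambda_n^{-M})$ for all $j$ and $M$. Each derivative of a realization costs at most a fixed power of $\lambda_n$, and $N_n\to\infty$. By \eqref{res} and Lemma \ref{lem4}, the realizations of $E(X_n^*)$ are therefore negligible. The modes $E^2_{00}(X_n^*)$ contain no phase. By Lemma \ref{lemNL}, their realizations are $O(\lambda_n^{-13})$ in every $C^j$.

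Summing over $n$, we reach two conclusions. First, the left-hand side of the vorticity equation in \eqref{vort}, evaluated at $(\theta^{\rm app},\psi)$, is bounded on $[t_{n_0},0)\times\R^2$ together with all its derivatives. Second,
$$\partial_t\theta^{\rm app}+u\cdot\nabla\theta^{\rm app}=\sum_ng_n,$$
where $g_n$ is the part of the error located in $9h_n\le z\le11h_n$, and the sequence $g_n$ is negligible. The function $g_n$ vanishes for $t<t_{n-1}^\sharp$, and it is supported in $|x-c_n(t)|\le\ell_n$. Here we set $c_n=x_n$ before $t_n$, and $t^\sharp_{n_0-1}=t_{n_0}$.

\subsection{Step 2: removing the heat source}
Let $\Phi_{t',t}$ be the flow of $u$ from time $t$ to time $t'$. We put
$$\theta_n^{\rm c}(t)=-\int_{t_{n_0}}^tg_n(t')\circ\Phi_{t',t}\,dt',\qquad\theta=\theta^{\rm app}+\sum_n\theta_n^{\rm c}.$$
The sum is finite for each $t<0$, and $\theta$ solves \eqref{v2} exactly. We claim that the sequence $\theta_n^{\rm c}$ is negligible. Since $\nabla u$ is very large, we estimate the flow in the profile variables.

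Consider the moving rectangle $\mathcal R_n(t)=\{|x-c_n(t)|\le2\ell_n\}\times[8h_n,12h_n]$. Inside it, $u$ is the velocity of generation $n-1$ for $t^\sharp_{n-1}\le t\le t_n$, and that of generation $n$ for $t\ge t_n$. In both cases, \eqref{eik} shows that along a particle path the point $(y,z,\alpha,\beta)$ follows the vector field $V$ of Lemma \ref{lemNL}. For example,
$$\frac d{dt}(ky+m_1z)=k(\dot Sz-D_z\Psi)+\dot m_1z+m_1D_x\Psi=m_1D_x\Psi-kD_z\Psi .$$
The field $V$ and its derivatives of order at most $N_n-2$ are bounded by $\lambda_{n-1}^{-18}$, which is much smaller than $\ell_n$ and $h_n$. Hence a path which meets the support of $g_n$ stays in the interior of $\mathcal R_n(t)$ for all $t\in[t_{n-1}^\sharp,0)$.

For fixed $j$, the flow of $V$ has its derivatives of order $1$ to $j$ bounded uniformly in $n$. Going back to the variables $(x,z)$ costs a power of $\lambda_n$. We do this on the three time intervals separated by $t_n$ and $t_n^\flat$, and we compose the resulting maps. Along the paths in question, we obtain $|\nabla^j\Phi_{t',t}|\le C_j\lambda_n^{C_j}$.

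It follows that all spatial derivatives of $\theta_n^{\rm c}$ are $O(\lambda_n^{-M})$ for every $M$. Time derivatives are estimated from the transport equation, since in $\mathcal R_n(t)$ each derivative of $u$ is bounded by a power of $\lambda_n$. This proves the claim.

\subsection{Step 3: the force and the initial data}
We first modify the solution at early times. We multiply $\psi$ by a smooth function of time which vanishes near $t_{n_0}$ and equals $1$ for $t\ge t_{n_0+1}$, and we extend it by zero to $[-T,t_{n_0}]$. For $t\le t_{n_0+1}$, we redefine $\theta$ by solving \eqref{v2} backward in time. Then $u(-T)=0$ and $\theta(-T)\in C_c^\infty(\R^2)$.

Let $\mathcal F$ be the left-hand side of the vorticity equation in \eqref{vort} for the pair $(\theta,\psi)$. By Steps 1 and 2, all the derivatives of $\mathcal F$ are bounded on $[-T,0)\times\R^2$, so $\mathcal F$ extends smoothly to $t=0$. It is supported in $[-1,1]^2$. It has zero mean in space, since each of its terms is the divergence of a compactly supported field. With $\chi_0=\chi/\int\chi$ and $\mathcal F_0(t,z)=\int\mathcal F\,dx$, we set
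$$f_1=-\chi_0(x)\int_{-\infty}^z\mathcal F_0(t,z')\,dz',\qquad f_2=\int_{-\infty}^x\big(\mathcal F(t,x',z)-\chi_0(x')\mathcal F_0(t,z)\big)dx' .$$
Then $f\in C_c^\infty([-T,0]\times\R^2)$ and $\operatorname{curl}f=\mathcal F$. Thus \eqref{vort} holds, and the momentum equation is satisfied for $t<0$ with a smooth pressure.

\subsection{Step 4: blow-up}
The functions $\bar\theta$, $\bar\psi$ and $\sum_n\theta_n^{\rm c}$ are smooth up to $t=0$. The modes of $\theta$ and $u$ in generation $n$ have either amplitude $\cO(\lambda^{-40})$ and frequency $O(\lambda^{60})$, or amplitude $\cO(\lambda^{-67})$ and frequency $O(\lambda^{120})$. Their total $C^{1/2}$ norm is thus $O(\lambda_n^{-5})$. Hence $(u,\theta)$ is bounded in $C^{1/2}$.

Let $n$ be large and $t\ge t_{n+1}$. We integrate $\partial_x\theta(t)$ against $\chi(Ly)e^{-i\alpha}$ over the strip $9h\le z\le11h$. By \eqref{res} and Definition \ref{defpump}, the contribution of the mode $(0,1)$ has modulus at least $c_0kah/(2L)$. The other modes of $\partial_x\theta$ have amplitude $\cO(\lambda^{53})$. After multiplication by $e^{-i\alpha}$, they oscillate in $y$ with a frequency at least $k=\lambda^{60}$. One integration by parts shows that their contribution is bounded, and so is that of the smooth part. Since $ka=\lambda^{20}$, we get
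$$\|\partial_x\theta(t)\|_{L^1}\ge\lambda_n^{19}\qquad\text{for }t_{n+1}\le t<0 .$$

In the same way, we integrate $\omega$ against $\chi(Ly)e^{-i\beta}$ over the same strip and over $t\in J_N$. By \eqref{modes} and Lemma \ref{lem2}, the contribution of the mode $(1,0)$ has modulus at least $c_0k^2\lambda^{-70}h/L$. The contribution of the other terms is again bounded. Therefore
$$\int_{t_n}^{t_{n+1}}\|\omega(t)\|_{L^1}\,dt\ge\lambda_n^{49}.$$
After a translation of time by $T$, these two bounds give \eqref{blow}. Theorems \ref{th1} and \ref{th2} are proved. \qed

\end{document}
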